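\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathfrak{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ren}{\mathrm{ren}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

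\title[Sharp stability and soliton resolution for KdV]{Sharp stability of KdV multisolitons\\ and soliton resolution in $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solution of the Korteweg--de Vries equation starting at a small distance $\delta$ in $H^{-1}(\R)$ from a manifold of multisolitons stays within distance $C\delta$ of it, with $C$ uniform over the manifold. We also prove that multisolitons are asymptotically stable in this space. The latter follows from a soliton resolution theorem for arbitrary data in $H^{-1}(\R)$: each negative eigenvalue of the Lax operator produces one soliton, and the remainder tends to zero, in a uniformly local norm on the whole line and in $H^{-1}$ on the right half-line.
\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries equation
\begin{equation}\label{KdV}\tag{KdV}
\partial_t q=-q'''+6qq'
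\end{equation}
has the solitary waves $S_\beta(x-4\beta^2t-x_0)$, where $S_\beta(x)=-2\beta^2\sech^2(\beta x)$ and $\beta>0$. Since the experiments of Zabusky and Kruskal \cite{ZK}, two things have been expected of these waves: they survive both perturbation and collision, and nothing else survives. We address both expectations in $H^{-1}(\R)$, the largest space of the $H^s$ scale in which \eqref{KdV} is well-posed \cite{KV19,Mol}.

\begin{definition}[Multisolitons]
For $\beta_1>\dots>\beta_N>0$, let $\M_{\vec\beta}$ be the set of functions
$$
Q_{\vec\beta,\vec c}(x)=-2\partial_x^2\log\det\Bigl[\delta_{\mu\nu}+\tfrac{1}{\beta_\mu+\beta_\nu}e^{-\beta_\mu(x-c_\mu)-\beta_\nu(x-c_\nu)}\Bigr]_{\mu,\nu=1}^N,\qquad \vec c\in\R^N.
$$
\end{definition}

Killip and Vi\c{s}an \cite{KV} proved that $\M_{\vec\beta}$ is orbitally stable in $H^{-1}$: for each $\eps>0$ there is a $\delta>0$ such that solutions starting within $\delta$ of $\M_{\vec\beta}$ stay within $\eps$ of it. Their proof is by compactness. It gives no quantitative relation between $\eps$ and $\delta$, and it does not describe the solution as $t\to\infty$. Our main theorem does both.

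For an open interval $\Omega$, let $\|f\|_{H^{-1}(\Omega)}$ be the supremum of $|\langle f,\varphi\rangle|$ over $\varphi\in C_c^\infty(\Omega)$ with $\|\varphi\|_{H^1}\le1$. Our substitute for the supremum norm is
$$
\|f\|_X:=\sup_{y\in\R}\|f\|_{H^{-1}((y,y+1))}\le\|f\|_{L^\infty}.
$$

\begin{theorem}[Sharp orbital and asymptotic stability]\label{T:main}
Fix $N\ge1$ and $\beta_1>\dots>\beta_N>0$. There are $\delta_0,C>0$ such that every solution of \eqref{KdV} with $\delta:=\dist_{H^{-1}}(q(0),\M_{\vec\beta})\le\delta_0$ satisfies
\begin{equation}\label{E:lip}
\sup_{t\in\R}\ \dist_{H^{-1}}\bigl(q(t),\M_{\vec\beta}\bigr)\le C\delta.
\end{equation}
Moreover, there are parameters $\tilde\beta_j$ with $|\tilde\beta_j-\beta_j|\le C\delta$ and positions $x_j(t)=4\tilde\beta_j^2t+O(\sqrt t)$, $t\geq 1$, for which $r(t):=q(t)-\sum_{j\le N}S_{\tilde\beta_j}(\cdot-x_j(t))$ obeys
\begin{equation}\label{E:as}
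\limsup_{t\to\infty}\|r(t)\|_X\le C\delta^{4/3}\qtq{and}\lim_{t\to\infty}\|r(t)\|_{H^{-1}(x>vt)}=0\ \text{ for all }v>C\delta^{4/3}.
\end{equation}
\end{theorem}

The powers of $\delta$ here are optimal. For \eqref{E:lip}, take $t=0$. For \eqref{E:as}, take an exact $(N+1)$-soliton whose additional soliton is far away and has parameter $\delta^{2/3}$. That soliton has norm $\approx\delta$, while its height and speed are $\approx\delta^{4/3}$.

The asymptotic statement comes from a result that needs no smallness at all. For $q\in H^{-1}$, the operator $L_q=-\partial^2+q$ has $J^*\in\{0,1,\dots,\infty\}$ negative eigenvalues. They are simple and conserved by the flow. We write them as $-\beta_j(q)^2$, with $\beta_1(q)>\beta_2(q)>\cdots$, and set $\beta_j(q)=0$ for $j>J^*$. When $J^*$ is finite, $J\to J^*$ means $J=J^*$.

\begin{theorem}[Soliton resolution]\label{T:res}
Let $q$ be the solution of \eqref{KdV} with arbitrary real data $q(0)\in H^{-1}(\R)$, and let $\beta_j=\beta_j(q(0))$. There are positions $x_j(t)=4\beta_j^2t+O_{j,q}(\sqrt t)$, $t\geq1$, such that for each finite $0\le J\le J^*$ the remainder
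$$
r_J(t):=q(t)-\sum_{j=1}^JS_{\beta_j}(\cdot-x_j(t))
$$
satisfies
\begin{equation}\label{E:resX}
\limsup_{t\to\infty}\|r_J(t)\|_X\le2\beta_{J+1}^2.
\end{equation}
Furthermore,
\begin{equation}\label{E:resH}
\lim_{v\downarrow0}\ \limsup_{J\to J^*}\ \limsup_{t\to\infty}\|r_J(t)\|_{H^{-1}(x>-vt)}=0.
\end{equation}
\end{theorem}

The right-hand side of \eqref{E:resX} vanishes as $J\to J^*$. This estimate covers the whole line, including the region occupied by radiation. Convergence in $H^{-1}(x>-vt)$ for a fixed $v>0$ is not to be expected, since radiation of frequency $\xi$ has velocity $-3\xi^2$. Nor need $x_j(t)-4\beta_j^2t$ converge; see \cite{MM}. We obtain no rate of convergence. Negative times are covered by the symmetry $q(t,x)\mapsto q(-t,-x)$.

\begin{corollary}\label{C:Hs}
\textup{(a)} For $s\in\{0,1\}$, the bound \eqref{E:lip} remains true when both distances are measured in $H^s$.

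\textup{(b)} If $q(0)\in L^2$, then \eqref{E:resH} holds in $L^2(x>-vt)$.

\textup{(c)} If $q(0)\in H^1$, then \eqref{E:resX} holds in $L^\infty(\R)$. In particular, $\|q(t)\|_{L^\infty}\to0$ as $t\to\infty$ if and only if $L_{q(0)}\ge0$.
\end{corollary}

We now compare these results with earlier work. Orbital stability of one soliton is due to Benjamin \cite{Ben} and Bona \cite{Bona} in $H^1$ and to Merle and Vega \cite{MV} in $L^2$. For asymptotic stability in these spaces, see \cite{MM,MV}. Buckmaster and Koch \cite{BK} used the Miura map to prove orbital stability of one soliton in $H^{-1}$, together with asymptotic stability on $x>vt$ for perturbations that are small in terms of $v>0$.

For multisolitons, Maddocks and Sachs \cite{MS} proved orbital stability in $H^N$, and Laurens \cite{Lau} solved the associated global variational problem. Martel, Merle, and Tsai \cite{MMT} in $H^1$, and Alejo, Mu\~noz, and Vega \cite{AMV} in $L^2$, treated solitons that are ordered by speed and separated by a large distance $L$. For these they obtained the bound $C(\delta+e^{-\gamma L})$ at positive times, and asymptotic stability on a half-line moving to the right. They reach other multisolitons through well-posedness, which forfeits uniformity in $\vec c$. That uniformity, and the space $H^{-1}$, were achieved in \cite{KV}. For the cubic NLS, low-regularity stability was proved through B\"acklund transformations in \cite{MP,KT}.

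Soliton resolution for \eqref{KdV} is classical for smooth, well-localized data \cite{ES,GT}. Eckhardt \cite{Eck} treated integrable reflectionless data. For the Benjamin--Ono equation, G\'erard's explicit formula has recently led to resolution theorems under decay hypotheses (see \cite{GGM,PT}). It has also led to a soliton-or-zero dichotomy for all $L^2$ data, on windows moving at constant speed \cite{BKV}. We know of no earlier resolution theorem for \eqref{KdV} that covers all data, or even all small data, in any space $H^s(\R)$.

Our proofs rest on two further results. The first concerns the renormalized perturbation determinant of \cite{Ryb,KVZ}. For $\Im k>0$, let
$$
K(k;q)=(-\partial^2-k^2)^{-\frac12}\,q\,(-\partial^2-k^2)^{-\frac12}\qtq{and}a_\ren(k;q)={\det}_2\bigl(1+K(k;q)\bigr).
$$
For $\kappa>\beta_1(q)$, let $\alpha(\kappa;q)=-\log a_\ren(i\kappa;q)$ and
$$
D(q):=\alpha(\kappa;q)-\sum_{j=1}^NG\bigl(\tfrac{\beta_j(q)}{\kappa}\bigr),\qtq{where}G(b)=\log\tfrac{1+b}{1-b}-2b\ge\tfrac23b^3.
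$$
The variational characterization of \cite{KV} says that $D\ge0$, with equality only at multisolitons. We make this quantitative.

\begin{theorem}[Variational stability]\label{T:var}
Fix $N\ge1$, $A,d>0$, and $\kappa\ge1+4A^2$. Suppose that $\|q\|_{H^{-1}}<A$ and that $\beta_j(q)-\beta_{j+1}(q)>d$ for $1\le j\le N$. Then
$$
\dist_{H^{-1}}\bigl(q,\M_{(\beta_1(q),\dots,\beta_N(q))}\bigr)^2\lesssim_{N,A,d,\kappa}D(q).
$$
\end{theorem}

The proof removes the solitons and then restores them, a strategy we take from \cite{MV,MP,BK,KT}. Here $D$ measures what is left after the removal, so only the restoration has to be estimated.

The second result is the main new ingredient. Let $g(x;z,q)$ be the diagonal Green's function of $L_q$. Recall that $q$ is called \emph{reflectionless} on $(0,\infty)$ if, for each $x$, $\arg g(x;\lambda+i0,q)=\frac\pi2$ for almost every $\lambda>0$.

\begin{theorem}[Asymptotic reflectionlessness]\label{T:refl}
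Let $q$ be an $H^{-1}$ solution of \eqref{KdV}. If $|t_n|+|y_n|\to\infty$, then $\arg g(y_n;\lambda+i0,q(t_n))\to\frac\pi2$ weak-$*$ in $L^\infty((0,\infty),d\lambda)$.
\end{theorem}

This is modeled on Remling's theorem \cite{Rem}, which builds on \cite{BP} and asserts that limits of a potential under translation are reflectionless on the absolutely continuous spectrum. Kotani \cite{Kot} gave an extension to KdV flows on a special class of initial data, and Remling \cite{Rem2} raised the corresponding question for Toda flows. The proof for translations uses a monotonicity of transfer matrices that we do not have in the time direction. We replace it with a Phragm\'en--Lindel\"of argument whose boundary data are controlled by the trace formula. The use of the trace formula to control positive energies goes back to Deift and Killip \cite{DK}.

Section~\ref{S:G} collects known facts and estimates on $g$. Theorem~\ref{T:var} is proved in Section~\ref{S:V}. In Section~\ref{S:W} we locate the eigenfunctions of $L_{q(t)}$ and prove Theorem~\ref{T:refl}. Sections~\ref{S:L} and~\ref{S:R} contain the proofs of \eqref{E:resX} and \eqref{E:resH}, respectively. We deduce Theorem~\ref{T:main} in Section~\ref{S:OS} and Corollary~\ref{C:Hs} in Section~\ref{S:Hs}.

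\section{The diagonal Green's function}\label{S:G}

This section records the results that we quote and proves the basic bounds on $g$. All potentials are real, and $\|f\|_{H^s}^2=\int(1+\xi^2)^s|\hat f|^2\,d\xi$. The letter $A$ denotes a bound on the $H^{-1}$ norms of the potentials under discussion; implicit constants may depend on it.

From \cite[\S1]{KV} we have the Hilbert--Schmidt bound
\begin{equation}\label{E:HS}
\|K(k;q)\|_{\I_2}^2\le\frac{|k|}{(\Im k)^2}\int\frac{|\hat q(\xi)|^2}{\xi^2+4|k|^2}\,d\xi,
\end{equation}
with equality for $K_\kappa(q):=K(i\kappa;q)$. Thus for $\kappa\ge1+4A^2$,
\begin{equation}\label{E:series}
\|K_\kappa(q)\|_{\I_2}\le\tfrac12\qtq{and}\alpha(\kappa;q)=\sum_{m\ge2}\tfrac{(-1)^m}{m}\tr K_\kappa(q)^m.
\end{equation}
In particular, $L_q$ has form domain $H^1$ and essential spectrum $[0,\infty)$. By the min-max principle, each $\beta_j(q)^2$ is Lipschitz on bounded subsets of $H^{-1}$.

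For every $\kappa>\beta_1(q)$, the eigenvalues $\mu$ of $K_\kappa(q)$ exceed $-1$ and $\alpha=\sum[\mu-\log(1+\mu)]$. Each summand is $\gtrsim\min(\mu^2,|\mu|)$. Hence
\begin{equation}\label{E:coercive}
\|q\|_{H^{-1}}^2\lesssim_\kappa\alpha(\kappa;q)+\alpha(\kappa;q)^2,
\end{equation}
with a constant that depends only on $\kappa$.

\begin{prop}[\cite{KV19,KV}]\label{P:flow}
The \eqref{KdV} flow extends from Schwartz space $\Sch$ to a continuous map $\R\times H^{-1}\to H^{-1}$. Bounded sets of data have uniformly bounded orbits. Each orbit is equicontinuous in $H^{-1}$, that is, its high frequencies are uniformly small. The function $a_\ren(\cdot\,;q)$ is holomorphic in $\C^+$ and conserved, and its zeros are the points $i\beta_j(q)$, $j\leq J^*$.
\end{prop}

For a Schwartz solution $q$, the following system is compatible:
\begin{equation}\label{E:Lax}
-\psi''+q\psi=z\psi,\qquad\partial_t\psi=(2q+4z)\psi'-q'\psi.
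\end{equation}
We always write $z=k^2$ with $\Im k\ge0$, taking $k>0$ when $z>0$. We also set $\eta=|\Im z|$ and $\vartheta=kx+4k^3t$.

\begin{prop}[See \cite{DT,GT,ZF} and {\cite[\S2]{KV}}]\label{P:classical}
For Schwartz potentials the following hold.

\textup{(a)} The Jost solutions, normalized by $f_\pm\sim e^{\pm i\vartheta}$ as $x\to\pm\infty$, solve \eqref{E:Lax}. They are holomorphic for $\Im k>0$ and continuous up to $\R$. Moreover,
$$
f_+f_-'-f_+'f_-=-2ik\,a(k)\qtq{and}g=\frac{f_+f_-}{-2ik\,a(k)},
$$
where $a(k)=a(k;q)$ is conserved, and its zeros are the simple zeros $i\beta_j(q)$. For $k>0$ we have $\Im(f_\pm'\bar f_\pm)=\pm k$ and $f_-=a\bar f_++bf_+$ with $|a|^2-|b|^2=1$.

\textup{(b)} For $\kappa>\beta_1(q)$,
\begin{equation}\label{E:trace}
\alpha(\kappa;q)=\sum_jG\bigl(\tfrac{\beta_j(q)}\kappa\bigr)+\frac1{\pi\kappa}\int_\R\frac{k^2\log|a(k)|}{k^2+\kappa^2}\,dk.
\end{equation}
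In addition, with equality for multisolitons,
\begin{equation}\label{E:ZF}
\int q^2\,dx\ge\tfrac{16}3\sum_j\beta_j(q)^3\qtq{and}\int(q')^2+2q^3\,dx\ge-\tfrac{64}5\sum_j\beta_j(q)^5.
\end{equation}

\textup{(c)} Let $p\in\Sch$ and $\beta>\beta_1(p)$, and let $f_\pm$ be the Jost solutions for $p$ at $k=i\beta$. If $c_\pm>0$, then $q=p-2\partial^2\log(c_+f_++c_-f_-)$ belongs to $\Sch$ and $a(k;q)=\frac{k-i\beta}{k+i\beta}a(k;p)$. Every $q\in\Sch$ with $\beta_1(q)=\beta>0$ arises in this way.

\textup{(d)} $q\in\M_{\vec\beta}$ if and only if $a(k;q)=\prod_{j\le N}\frac{k-i\beta_j}{k+i\beta_j}$.
\end{prop}

By approximation, \eqref{E:trace} gives
\begin{equation}\label{E:LT}
\alpha(\kappa;q)\ge\sum_jG\bigl(\tfrac{\beta_j(q)}\kappa\bigr)\qtq{for all}q\in H^{-1}.
\end{equation}

For $q\in H^{-1}$, put $R_q(z)=(L_q-z)^{-1}$ and $g(x;z,q)=[R_q(z)\delta_x](x)$. This is a Herglotz function of $z$, and it equals $\frac i{2k}$ when $q=0$. The trace argument in the next proof is from \cite{KV19}.

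\begin{lemma}\label{L:g}
Let $z$ range over a compact subset of $\C\setminus\{0\}$ and write $d_q=\dist(z,\spec L_q)$. Then
\begin{equation}\label{E:gLip}
\|R_q(z)\|_{H^{-1}\to H^1}\lesssim d_q^{-1},\qquad\|g(\cdot\,;z,q)-g(\cdot\,;z,p)\|_{H^1}\lesssim(d_qd_p)^{-1}\|q-p\|_{H^{-1}}.
\end{equation}
If $z<\inf\spec L_q$, then $g\gtrsim1$. If $z\notin\R$, then
\begin{equation}\label{E:rho}
\eta\lesssim|g|\lesssim\eta^{-1}\qtq{and}\|\rho\|_{H^1}\lesssim\eta^{-4},\qtq{where}\rho:=\tfrac1g+2ik.
\end{equation}
\end{lemma}

\begin{proof}
Fix a large $\kappa$. By \eqref{E:series}, $L_q+\kappa^2\approx-\partial^2+\kappa^2$ as quadratic forms. The resolvent bound then follows from the spectral theorem. For $f\in C_c^\infty$,
$$
\int f(x)\bigl[g(x;z,q)-g(x;z,p)\bigr]\,dx=\tr\bigl\{fR_q(z)(p-q)R_p(z)\bigr\}.
$$
This is $O\bigl((d_qd_p)^{-1}\|K_1(f)\|_{\I_2}\|K_1(p-q)\|_{\I_2}\bigr)$, so \eqref{E:gLip} follows from \eqref{E:HS} and duality.

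Let $u=R_q(-\kappa^2)\delta_x$. The comparison of forms gives $u(x)\gtrsim1$ and $\|u\|_{H^1}\lesssim1$. As $g$ increases with $z$ below the spectrum, $g\gtrsim1$ there. Since $u(x)^2\le\|u\|_{L^2}\|u'\|_{L^2}$, we also have $\|u\|_{L^2}\gtrsim1$. Thus
$$
|\Im g|=\eta\|R_q(z)\delta_x\|_{L^2}^2\gtrsim\eta\|u\|_{L^2}^2\gtrsim\eta.
$$
Finally, $\rho=2ik(g-\frac i{2k})/g$ and $\rho'=-g'/g^2$, so \eqref{E:gLip} with $p=0$ bounds $\rho$.
\end{proof}

We say that $q_n\to\phi$ \emph{locally} if $q_n$ is bounded in $H^{-1}$ and $\chi q_n\to\chi\phi$ in $H^{-1}$ for every $\chi\in C_c^\infty$. By density, this then holds for every $\chi\in H^1$. The resolvent identity now shows that
\begin{equation}\label{E:src}
R_{q_n}(z)f\to R_\phi(z)f\quad\text{in }H^1\text{ for each }f\in H^{-1},
\end{equation}
provided $z$ stays a positive distance from all the spectra involved. By equicontinuity, every sequence $q(t_n,\cdot+y_n)$ drawn from a single orbit has a locally convergent subsequence.

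\section{Variational stability of multisolitons}\label{S:V}

Here we prove Theorem~\ref{T:var}, followed by a matching upper bound on $D$.

We first express Proposition~\ref{P:classical}(c) through $g=g(\cdot\,;-\beta^2,p)$. The product $f_+f_-$ is a multiple of $g$, and $\partial\log(f_-/f_+)=1/g$. Hence $c_+f_++c_-f_-$ is a multiple of $\sqrt g\cosh\theta$, where $\theta(x)=\int_y^x\frac1{2g}$ and $y\in\R$ parameterizes $c_+/c_-$. The new potential is therefore
$$
\B_{\beta,y}\,p:=p-\partial\Bigl[\frac{g'}g+\rho\tanh\theta\Bigr]-2\beta\,\partial\tanh\theta,\qtq{where}\rho=\tfrac1g-2\beta.
$$

\begin{lemma}\label{L:B}
Let $p,\tilde p\in\Sch$ have $H^{-1}$ norm at most $A$. Suppose that $\beta_1(p)+d\le\beta\le A$ and $\beta_1(\tilde p)+d\le\tilde\beta\le A$ for some $d>0$. Then, uniformly in $y$,
$$
\|\B_{\beta,y}\,p-\B_{\tilde\beta,y}\,\tilde p\|_{H^{-1}}\lesssim_{A,d}\eps:=\|p-\tilde p\|_{H^{-1}}+|\beta-\tilde\beta|.
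$$
\end{lemma}

\begin{proof}
Assume $\beta\le\tilde\beta$. We first move $\beta$ to $\tilde\beta$, using \eqref{E:gLip} and Cauchy's estimate in $z$, and then move $p$ to $\tilde p$. This gives
$$
\bigl\|\bigl(g-\tfrac1{2\beta}\bigr)-\bigl(\tilde g-\tfrac1{2\tilde\beta}\bigr)\bigr\|_{H^1}\lesssim\eps.
$$
As $g,\tilde g\approx1$, the functions $g'/g$ and $\rho$ are bounded in $L^2$ and lie within $O(\eps)$ of their counterparts in $L^2$. Moreover, $\theta/(x-y)\approx1\approx\tilde\theta/(x-y)$ and $|\theta-\tilde\theta|\lesssim\eps|x-y|$. So for some $c>0$,
$$
|\tanh\theta-\tanh\tilde\theta|\lesssim\eps e^{-c|x-y|}\qtq{and}|\partial\tanh\theta|\lesssim e^{-c|x-y|}.
$$
These bounds control every term in the difference.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:var}]
Write $\beta_j=\beta_j(q)$ and suppose first that $q\in\Sch$. Proposition~\ref{P:classical}(c) provides $p_0=q,p_1,\dots,p_N\in\Sch$ and $y_j\in\R$ with $p_{j-1}=\B_{\beta_j,y_j}p_j$. Each step from $p_{j-1}$ to $p_j$ deletes one eigenvalue and preserves $|a|$ on $\R$. By \eqref{E:trace},
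$$
\alpha(\kappa;p_j)\le\alpha(\kappa;q)\lesssim1\qtq{and}\alpha(\kappa;p_N)=D(q).
$$
By \eqref{E:coercive}, all the $p_j$ are bounded in $H^{-1}$ and $\|p_N\|_{H^{-1}}^2\lesssim D(q)$.

Now let $P_N=0$ and $P_{j-1}=\B_{\beta_j,y_j}P_j$. By Proposition~\ref{P:classical}, these are multisolitons, they are bounded in $L^2$, and $P_0\in\M_{\vec\beta}$. Applying Lemma~\ref{L:B} $N$ times yields
$$
\|q-P_0\|_{H^{-1}}^2\lesssim\|p_N\|_{H^{-1}}^2\lesssim D(q).
$$
This proves the theorem for $q\in\Sch$.

When $q\in\M_{\vec\beta}$, we have $p_N=0$ and so $q=\B_{\beta_1,y_1}\cdots\B_{\beta_N,y_N}0$. Changing the $\beta_j$ in this formula and using Lemma~\ref{L:B}, we find
\begin{equation}\label{E:Haus}
\sup_{Q\in\M_{\vec\beta}}\dist_{H^{-1}}\bigl(Q,\M_{\vec\beta'}\bigr)\lesssim|\vec\beta-\vec\beta'|,
\end{equation}
uniformly on compact sets of strictly decreasing positive $N$-tuples. The theorem for general $q$ follows by approximation, using \eqref{E:Haus} and the continuity of $\alpha$ and $\beta_j$.
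\end{proof}

\begin{lemma}\label{L:Taylor}
Fix $\vec\beta$, let $A\ge1+\sup_{Q\in\M_{\vec\beta}}\|Q\|_{H^{-1}}$, and let $\kappa=1+4A^2$. There is a $\delta_1>0$ with the following property. For $Q\in\M_{\vec\beta}$, $\|h\|_{H^{-1}}=1$, and $j\le N$, the function $\tau\mapsto\beta_j(Q+\tau h)$ extends holomorphically to $|\tau|<2\delta_1$, with a bound independent of $Q$ and $h$. Moreover, if $\delta=\dist_{H^{-1}}(q,\M_{\vec\beta})<\delta_1$, then
\begin{equation}\label{E:upper}
\max_{j\le N}|\beta_j(q)-\beta_j|\lesssim\delta\qtq{and}\beta_{N+1}(q)^3\lesssim D(q)\lesssim\delta^2.
\end{equation}
\end{lemma}

\begin{proof}
Surround the points $-\beta_j^2$ by small disjoint circles. By \eqref{E:gLip}, the Neumann series for $R_{Q+\tau h}(z)$ converges on these circles for complex $|\tau|<2\delta_1$, with $\delta_1$ independent of $Q$ and $h$. The Riesz projections are holomorphic in $\tau$ and so have rank one. Each circle therefore encloses one eigenvalue, which is holomorphic in $\tau$. For real $\tau$ it is the $j$th eigenvalue, by min-max, provided $\delta_1$ is small.

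Together with \eqref{E:series}, this shows that $D(Q+\tau h)$ is also holomorphic and uniformly bounded. It vanishes at $\tau=0$ and is non-negative for real $\tau$, so it vanishes to second order. Now \eqref{E:upper} follows from the Schwarz lemma and \eqref{E:LT}.
\end{proof}

\section{Weyl solutions in spacetime}\label{S:W}

This section contains the proof of Theorem~\ref{T:refl}. We begin with a crude estimate on solutions of \eqref{E:Lax}, which degenerates at the real axis. The maximum principle will then remove the degeneration.

Let $q$ be a Schwartz solution with $\sup_t\|q(t)\|_{H^{-1}}\le A$, and abbreviate $g(t,x)=g(x;z,q(t))$. For $z\notin(-\infty,0]$ the Jost solutions never vanish, so we may define
$$
\psi_\pm(t,x)=\frac{f_\pm(t,x)}{f_\pm(0,0)}.\qquad\text{Note that}\quad\psi_+\psi_-=\frac{g(t,x)}{g(0,0)}.
$$
Throughout, $T=1+|t|+|x|$.

\begin{lemma}\label{L:psi}
For non-real $z$ in a compact subset of $\C\setminus\{0\}$,
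$$
\Bigl|\log\bigl|e^{\mp i\vartheta}\psi_\pm(t,x)\bigr|\Bigr|\lesssim\eta^{-4}\sqrt T.
$$
\end{lemma}

\begin{proof}
Write $e^{2i\vartheta}\psi_-/\psi_+=e^\Psi$ with $\Psi(0,0)=0$. By \eqref{E:Lax},
$$
\partial_x\Psi=2ik+\tfrac1g=\rho\qtq{and}\partial_t\Psi=8ik^3+\tfrac{2q+4z}g=(2q+4z)\rho-4ikq.
$$
(The compatibility of these equations is the conservation law for $1/g$ used in \cite{KV19}.) Thus \eqref{E:rho} gives $\|\partial_x\Psi\|_{L^2}+\|\partial_t\Psi\|_{H^{-1}}\lesssim\eta^{-4}$ at all times.

Choose $\chi\ge0$ supported in $[-T,T]$ with $\int\chi=1$ and $\|\chi\|_{H^1}\lesssim T^{-1/2}$. By Cauchy--Schwarz, both $\Psi(t,x)-\int\chi\Psi(t)$ and $\Psi(0,0)-\int\chi\Psi(0)$ are $O(\eta^{-4}\sqrt T)$. The two averages differ by $O(\eta^{-4}|t|T^{-1/2})$. Hence $|\Psi(t,x)|\lesssim\eta^{-4}\sqrt T$. This controls the quotient of the two functions $e^{\mp i\vartheta}\psi_\pm$, while \eqref{E:rho} controls their product.
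\end{proof}

Given an interval $I=[\lambda_-,\lambda_+]$, let $\Diamond$ be the open rhombus with diagonal $I$ whose sides make the angle $\pi/16$ with $I$. Let $\Delta=\Diamond\cap\C^+$. Part (a) below is an elementary case of the Levinson--Sj\"oberg theorem.

\begin{lemma}\label{L:PL}
Let $Z\subset\Diamond$ be compact and let $M>0$.

\textup{(a)} If $\Phi$ is subharmonic and bounded above in $\Diamond$, and $\Phi\le M\eta^{-4}$, then $\Phi\le C_ZM$ on $Z$.

\textup{(b)} If $\Phi\in C(\overline\Delta)$ is subharmonic in $\Delta$, with $\Phi\le M\eta^{-4}$ in $\Delta$ and $\Phi\le0$ on $I$, then $\Phi\le C_ZM\eta$ on $Z\cap\Delta$.
\end{lemma}

\begin{proof}
Let $\omega_-=(z-\lambda_-)^{-4}$ and $\omega_+=(\lambda_+-z)^{-4}$. In $\Diamond$ we have $|\arg\omega_\pm|<\frac\pi4$, and in $\Delta$ we have $\pm\Im\omega_\pm>0$. On the two sides issuing from $\lambda_\pm$, $|\arg\omega_\pm|=\frac\pi4$ and $|\omega_\pm|\approx\eta^{-4}$.

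For (a), consider $\Phi-CM\Re(\omega_++\omega_-)$ in $\Diamond$. For (b), consider $\Phi-CM\Im(\omega_+-\omega_-)$ in $\Delta$. If $C$ is large, each function is subharmonic, bounded above, and has non-positive upper limit at every boundary point other than $\lambda_\pm$. By Lindel\"of's maximum principle, it is non-positive. It remains to note that $|\omega_\pm|\lesssim1$ and $|\Im\omega_\pm|\lesssim\eta$ on $Z$.
\end{proof}

For the rest of the section, $q$ is an $H^{-1}$ solution and $q_\ell$ are Schwartz solutions with $q_\ell(0)\to q(0)$ in $H^{-1}$. All constants will be independent of $\ell$. We treat negative energies first.

\begin{prop}\label{P:eig}
Let $e_j(t)$ be a real $L^2$-normalized eigenfunction of $L_{q(t)}$ with eigenvalue $-\beta_j^2<0$, and let $x_j(t)$ be a point at which $|e_j(t)|$ is largest. Then for $t\ge1$, with constants depending on $j$ and $q$,
$$
\|e_j(t)\|_{H^1}\lesssim1,\qquad|e_j(t,x_j(t))|\gtrsim1,\qquad x_j(t)=4\beta_j^2t+O(\sqrt t).
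$$
\end{prop}

\begin{proof}
We drop the index $j$. The first bound follows from $L_q+\kappa^2\approx-\partial^2+\kappa^2$. The second follows from
$$
\beta^2\le-\langle q,e^2\rangle\lesssim\|e\|_{L^\infty}\|e\|_{H^1}.
$$

For the third, translate so that $e(0,0)\ne0$. Choose a small interval $I\subset(-\infty,0)$, centered at $-\beta^2$, that contains no other eigenvalue. For large $\ell$, it contains exactly one eigenvalue $\lambda_\ell$ of $L_{q_\ell}$, and $\lambda_\ell\to-\beta^2$. For the solution $q_\ell$, consider
$$
F_\pm(z)=(\lambda_\ell-z)\,g(0,0)\,\psi_\pm(t,x)=\frac{\lambda_\ell-z}{-2ik\,a(k)}\,f_\pm(t,x)f_\mp(0,0).
$$
These functions are holomorphic near $\overline\Diamond$. By \eqref{E:rho} and Lemma~\ref{L:psi}, we may apply Lemma~\ref{L:PL}(a) to $\log|e^{\mp i\vartheta}F_\pm|$ with $M\approx\sqrt T$. Thus $|e^{\mp i\vartheta}F_\pm|\le e^{C\sqrt T}$ at $z=\lambda_\ell$.

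At this value of $z$, the solutions $f_\pm$ of \eqref{E:Lax} are proportional as functions of $(t,x)$. So $F_\pm(\lambda_\ell)^2$ is the product of the residues of $g(0,0)$ and $g(t,x)$. By \eqref{E:gLip}, this product converges to $e(0,0)^2e(t,x)^2$. As $i\vartheta=-\beta(x-4\beta^2t)$ at $k=i\beta$, we obtain
$$
|e(0,0)\,e(t,x)|\le\exp\bigl\{-\beta|x-4\beta^2t|+C\sqrt{1+|t|+|x|}\bigr\}.
$$
Taking $x=x_j(t)$ and using the second bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:refl}]
Let $T_n=1+|t_n|+|y_n|$ and $g_n(z)=g(y_n;z,q(t_n))$. It is enough to treat subsequences along which $(t_n,y_n)/T_n$ has a limit $(t_*,y_*)$. This limit is non-zero, so $y_*+12\lambda t_*$ vanishes for at most one $\lambda$. Since $0\le\arg g_n\le\pi$, it suffices to prove weak convergence near each $\lambda_0>0$ with $y_*+12\lambda_0t_*\ne0$. By the symmetry $q(t,x)\mapsto q(-t,-x)$, we may assume this number is positive.

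Let $I=[\frac12\lambda_0,\frac32\lambda_0]$. We have $\Im\vartheta=[x+12t(\Re k)^2-4t(\Im k)^2]\Im k$. So there are a closed disk $Z\subset\Diamond$ centered at $\lambda_0$ and a $c>0$ such that
\begin{equation}\label{E:phase}
\Im\vartheta(t_n,y_n)\ge cT_n\eta\quad\text{on }Z\cap\Delta\text{ for all large }n.
\end{equation}

\emph{Step 1: Estimates for $q_\ell$.} Fix $0\le\chi\in C_c((0,\infty))$ with $\chi=1$ on $I$. Let $U_\ell\ge0$ be the Poisson integral in $\C^+$ of $\chi(\lambda)\log(4|a(\sqrt\lambda;q_\ell)|^2)$. By \eqref{E:trace}, $U_\ell(i)\lesssim1$.

For $k>0$, Proposition~\ref{P:classical}(a) gives
\begin{equation}\label{E:ratio}
\tfrac1{2|a|}\le|a|-|b|\le\bigl|f_-/f_+\bigr|\le|a|+|b|\le2|a|.
\end{equation}
Hence $|\psi_+/\psi_-|\le4|a|^2$ on $I$. By Lemma~\ref{L:psi}, we may apply Lemma~\ref{L:PL}(b) to $\log|e^{-2i\vartheta}\psi_+/\psi_-|-U_\ell$ with $M\approx\sqrt{T_n}$. Combining the result with \eqref{E:phase}, we get
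\begin{equation}\label{E:key}
\log\Bigl|\frac{\psi_+}{\psi_-}(t_n,y_n)\Bigr|\le U_\ell-2cT_n\eta+C\sqrt{T_n}\,\eta\le U_\ell-cT_n\eta\quad\text{on }Z\cap\Delta,
\end{equation}
for all $n$ beyond a threshold independent of $\ell$.

Next, let $m_\pm=\psi_\pm'(0,0)-\gamma_\ell$, where $\gamma_\ell\in\R$ is chosen so that $\Re m_+(i)=0$. For $z\in\C^+$,
$$
m_--m_+=\frac1{g(0,0)}\qtq{and}\pm\Im m_\pm=\eta\int_{\pm x>0}|\psi_\pm(0,x)|^2\,dx.
$$
So $\pm m_\pm$ are Herglotz functions with $|m_\pm(i)|\lesssim1$, and therefore $|m_\pm|\lesssim\eta^{-1}$ in $\Delta$. On $I$, Proposition~\ref{P:classical}(a) and \eqref{E:ratio} give
$$
|g(0,0)\Im m_\pm|=\frac1{2|a|}\Bigl|\frac{f_\mp(0,0)}{f_\pm(0,0)}\Bigr|\ge\frac1{4|a|^2}.
$$
The function $-\log|g(0,0)\Im m_\pm|-U_\ell$ is subharmonic in $\Delta$. It is at most $C\eta^{-4}$ there, by \eqref{E:rho} and by Lemma~\ref{L:psi} for $t=0$, $|x|\le1$. Thus Lemma~\ref{L:PL}(b) yields
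\begin{equation}\label{E:ac}
|g(0,0)\Im m_\pm|\gtrsim e^{-U_\ell}\quad\text{on }Z\cap\Delta.
\end{equation}

Finally, $\psi_\pm=\mathsf c+m_\pm\mathsf s$, where $\mathsf c$ and $\mathsf s$ solve \eqref{E:Lax} with $(\psi,\psi')=(1,\gamma_\ell)$ and $(0,1)$ at the origin. These functions are entire in $z$ and real on $\R$. In $\Delta$ we have $\mathsf s=g(0,0)(\psi_--\psi_+)$ and $\mathsf c=\psi_+-m_+\mathsf s$. So at $(t_n,y_n)$, both $\log|\mathsf c|$ and $\log|\mathsf s|$ are at most $C_n\eta^{-4}$ in $\Delta$, and by reflection in $\Diamond$. By Lemma~\ref{L:PL}(a), $\mathsf c$ and $\mathsf s$ are locally bounded in $\Diamond$, uniformly in $\ell$.

\emph{Step 2: The limit $\ell\to\infty$.} We apply the theorems of Harnack and Montel and pass to a diagonal subsequence in $\ell$. Then $U_\ell$ converges to a harmonic function $U\ge0$, and $m_\pm$ converge in $\C^+$ to limits that we again call $m_\pm$. For each $n$, $\mathsf c(t_n,y_n)$ and $\mathsf s(t_n,y_n)$ converge to functions $\mathsf c_n$ and $\mathsf s_n$ that are holomorphic in $\Diamond$ and real on $\Diamond\cap\R$. Setting $\psi_{\pm,n}=\mathsf c_n+m_\pm\mathsf s_n$ and using \eqref{E:gLip}, we have
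\begin{equation}\label{E:gn}
g_n=\frac{\psi_{+,n}\,\psi_{-,n}}{m_--m_+}\quad\text{in }\Delta.
\end{equation}
In particular, $\mathsf c_n$ and $\mathsf s_n$ have at most countably many common zeros.

Let $I_0=Z\cap\R$. Almost everywhere on $I_0$, the functions $U$, $m_\pm$, and $g(0,0)$ have finite boundary values. By \eqref{E:ac}, it follows that $\Im m_+>0>\Im m_-$ almost everywhere on $I_0$. Consequently, $\psi_{\pm,n}\ne0$ almost everywhere on $I_0$.

Let $h_n=\psi_{+,n}/\psi_{-,n}$, and let $F$ be holomorphic in $\C^+$ with $|F|=e^{-U}$. By \eqref{E:key}, $|Fh_n|\le e^{-cT_n\eta}$ on $Z\cap\Delta$. Given a polynomial $P$ and an integer $p\ge1$, Cauchy's theorem moves $\int_{I_0}(Fh_n)^pP\,d\lambda$ to the upper semicircle, where it tends to zero by dominated convergence. Therefore
\begin{equation}\label{E:moments}
(Fh_n)^p\to0\quad\text{weak-$*$ in }L^\infty(I_0)\text{ for each }p\ge1.
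\end{equation}

\emph{Step 3: The argument of $g_n$.} Because $\mathsf c_n$ and $\mathsf s_n$ are real, almost everywhere on $I_0$ we have
$$
\psi_{-,n}=\mathsf a\,\overline{\psi_{+,n}}+\mathsf b\,\psi_{+,n},\qtq{where}\mathsf a=\frac{m_+-m_-}{2i\Im m_+},\quad\mathsf b=\frac{m_--\overline{m_+}}{2i\Im m_+}.
$$
These coefficients do not depend on $n$. As $m_-$ and $\overline{m_+}$ both lie in the lower half-plane, $\mathsf r:=\mathsf b/\mathsf a$ satisfies $|\mathsf r|<1$. Writing $\zeta_n=\psi_{+,n}/\overline{\psi_{+,n}}$ and using \eqref{E:gn}, we find
$$
g_n=\frac{i|\psi_{+,n}|^2}{2\Im m_+}(1+\mathsf r\zeta_n)\qtq{and}\frac1{1+\mathsf r\zeta_n}=1-\mathsf bh_n.
$$
Define
$$
Y_n:=1-\frac{1-|\mathsf r|^2}{1+\mathsf r\zeta_n}=\mathsf r\zeta_n\,\frac{\overline{1+\mathsf r\zeta_n}}{1+\mathsf r\zeta_n}=|\mathsf r|^2+(1-|\mathsf r|^2)\,\mathsf bh_n.
$$
Then $|Y_n|=|\mathsf r|<1$ and
\begin{equation}\label{E:arg}
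\arg g_n=\tfrac\pi2-\arg(1-Y_n)=\tfrac\pi2+\sum_{p\ge1}\tfrac1p\Im Y_n^p.
\end{equation}

Consider the subset of $I_0$ on which $|F|\ge\eps$, $|\mathsf b|\le\eps^{-1}$, and $|\mathsf r|\le1-\eps$. There, \eqref{E:moments} and the binomial theorem show that $Y_n^p\to|\mathsf r|^{2p}$ weak-$*$. These limits are real, and the series \eqref{E:arg} converges uniformly. So $\arg g_n\to\frac\pi2$ weak-$*$ on this set. As $\eps\to0$, these sets exhaust $I_0$ up to measure zero.
\end{proof}

\section{Local limits}\label{S:L}

We now identify all local limits of an orbit and deduce \eqref{E:resX}. The first lemma is classical for regular potentials. We include a proof that applies in $H^{-1}$.

\begin{lemma}\label{L:rigid}
Let $\phi\in H^{-1}$ be reflectionless on $(0,\infty)$. If $L_\phi$ has no negative eigenvalue, then $\phi=0$. If it has exactly one, $-\beta^2$, with real normalized eigenfunction $e$, then $\phi=-4\beta e^2$ and $\phi$ is a translate of $S_\beta$.
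\end{lemma}

\begin{proof}
Consider the second case and fix $x$. The function $g(x;\cdot\,,\phi)$ is positive on $(-\infty,-\beta^2)$, and it is real and strictly increasing on $(-\beta^2,0)$. So for some $\mu\in[0,\beta^2]$, its argument is $\pi$ on $(-\beta^2,-\mu)$ and zero almost everywhere else on $(-\infty,0)$. The boundary argument determines a Herglotz function up to a positive factor. Moreover, $2\kappa g(x;-\kappa^2,\phi)\to1$ as $\kappa\to\infty$, because $K_\kappa(\phi)\to0$. Hence
$$
g(x;-\kappa^2,\phi)=\frac1{2\kappa}\,\frac{\kappa^2-\mu}{\kappa^2-\beta^2}=\frac1{2\kappa}+\frac{\beta\,e(x)^2}{\kappa(\kappa^2-\beta^2)},
$$
where we have identified $\mu$ from the residue at the eigenvalue. In the first case, the same reasoning gives $g=\frac1{2\kappa}$.

On the other hand, for $f\in C_c^\infty$ the resolvent expansion and \eqref{E:HS} give
\begin{align*}
\int f\,\bigl[\tfrac1{2\kappa}-g\bigr]\,dx&=\tr\{K_\kappa(f)K_\kappa(\phi)\}+O\bigl(\kappa^{-2}\|f\|_{L^\infty}\|K_\kappa(\phi)\|_{\I_2}^2\bigr)\\
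&=\tfrac1{4\kappa^3}\langle\phi,f\rangle+o(\kappa^{-3}).
\end{align*}
Thus $\phi=0$ in the first case and $\phi=-4\beta e^2$ in the second. In the second case, $e\in H^1$ solves $e''=\beta^2e-4\beta e^3$, so $e^2$ is a translate of $\frac\beta2\sech^2(\beta x)$.
\end{proof}

From here to the end of Section~\ref{S:R}, $q$ is as in Theorem~\ref{T:res}, $A\geq\sup_t\|q(t)\|_{H^{-1}}$, and $x_j(t)$ is as in Proposition~\ref{P:eig}. By that proposition, $|x_i(t)-x_j(t)|\to\infty$ when $i\ne j$.

\begin{prop}\label{P:limits}
Suppose that $t_n\to\infty$ and $q_n:=q(t_n,\cdot+y_n)\to\phi$ locally. If $\phi\ne0$, then for some $j$ the sequence $x_j(t_n)-y_n$ has a finite limit $y$, and $\phi=S_{\beta_j}(\cdot-y)$. Conversely, if $x_j(t_n)-y_n$ is bounded for some $j$, then $\phi\ne0$.
\end{prop}

\begin{proof}
By \eqref{E:src}, $g(x;z,q_n)\to g(x;z,\phi)$ for $z\in\C^+$. The arguments of these functions are the Poisson integrals of their boundary values. So Theorem~\ref{T:refl}, applied at the points $(t_n,y_n+x)$, shows that $\phi$ is reflectionless on $(0,\infty)$.

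Suppose $-\beta^2<0$ is an eigenvalue of $L_\phi$, with real normalized eigenfunction $e$. The spectrum of $L_{q_n}$ is independent of $n$ and discrete in $(-\infty,0)$. We integrate \eqref{E:src}, with $f=e$, over a small circle around $-\beta^2$. This shows that $\beta=\beta_j$ for some $j$ and that $\langle e_n,e\rangle e_n\to e$ in $H^1$, where $e_n=e_j(t_n,\cdot+y_n)$. Hence $|e_n|\to|e|$ uniformly. The points $x_j(t_n)-y_n$ are therefore bounded and accumulate only at maxima of $|e|$. Boundedness is possible for only one $j$, so $L_\phi$ has at most one negative eigenvalue. Lemma~\ref{L:rigid} now gives the first claim.

If $x_j(t_n)-y_n$ is bounded, then by Proposition~\ref{P:eig} a subsequence of $e_j(t_n,\cdot+y_n)$ has a non-zero weak limit in $H^1$. By local convergence, this limit is an eigenfunction of $L_\phi$ with eigenvalue $-\beta_j^2$. So $\phi\ne0$.
\end{proof}

In particular, as $t\to\infty$,
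\begin{equation}\label{E:window}
r_J(t,\cdot+x_j(t))\to0\quad\text{locally, for each }j\le J.
\end{equation}

\begin{proof}[Proof of \eqref{E:resX}]
Take any $t_n\to\infty$ and $y_n\in\R$. Pass to a subsequence along which $q(t_n,\cdot+y_n)$ has a local limit $\phi$ and each $x_j(t_n)-y_n$, $j\le J$, converges in $[-\infty,\infty]$. If one of these limits is finite, then $r_J(t_n,\cdot+y_n)\to0$ locally, by \eqref{E:window}. Otherwise $r_J(t_n,\cdot+y_n)\to\phi$ locally, and $\phi$ is either zero or a translate of some $S_{\beta_j}$ with $j>J$. In every case the limit is bounded pointwise by $2\beta_{J+1}^2$.
\end{proof}

\section{Escape of the radiation}\label{S:R}

In this section we prove \eqref{E:resH}, which completes the proof of Theorem~\ref{T:res}. We first show that the remainder cannot concentrate at frequency zero, where the group velocity vanishes. A virial argument then shows that it moves to the left.

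\begin{lemma}\label{L:low}
$\displaystyle\lim_{\sigma\downarrow0}\ \limsup_{J\to J^*}\ \limsup_{t\to\infty}\int_{|\xi|\le\sigma}|\widehat{r_J}(t,\xi)|^2\,d\xi=0.$
\end{lemma}

\begin{proof}
By \eqref{E:window}, the first $J$ solitons and $r_J(t)$ are asymptotically orthogonal in $H^{-1}$. So each has norm at most $A+o(1)$. Fix $\kappa\ge1+4A^2$ and write
$$
K_\kappa(q(t))=\sum_{j\le J}K_\kappa\bigl(S_{\beta_j}(\cdot-x_j(t))\bigr)+K_\kappa(r_J(t)).
$$
The product of two distinct summands tends to zero in trace norm. Indeed, after a translation, one factor is a fixed Hilbert--Schmidt operator, while the other is selfadjoint, bounded in $\I_2$, and tends to zero strongly. So the series \eqref{E:series} decouples, as in \cite[\S4]{KV}:
$$
\alpha(\kappa;q)=\sum_{j\le J}G\bigl(\tfrac{\beta_j}\kappa\bigr)+\alpha(\kappa;r_J(t))+o(1).
$$
A partition of unity gives $|\langle r,f_1f_2\rangle|\lesssim\|r\|_X\|f_1\|_{H^1}\|f_2\|_{H^1}$, and hence $\|K_\kappa(r)\|_\op\lesssim\|r\|_X$. Using \eqref{E:resX} for the terms $m\ge3$ of \eqref{E:series}, we deduce
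\begin{equation}\label{E:quad}
\alpha(\kappa;q)=\sum_{j\le J}G\bigl(\tfrac{\beta_j}\kappa\bigr)+\frac1{2\kappa}\int\frac{|\widehat{r_J}(t,\xi)|^2}{\xi^2+4\kappa^2}\,d\xi+O(\beta_{J+1}^2)+o(1).
\end{equation}

Suppose the lemma fails. Then there are $J_n\to J^*$ and $t_n\to\infty$ such that the measures $(1+\xi^2)^{-1}|\widehat{r_{J_n}}(t_n,\xi)|^2\,d\xi$ converge weakly on $[-\infty,\infty]$ to a finite measure $\nu$ with $\nu(\{0\})>0$. We may take $t_n$ so large that the errors in \eqref{E:quad} tend to zero for every rational $\kappa\geq1+4A^2$. By \eqref{E:LT}, $\sum\beta_j^3<\infty$. So analytic continuation yields
\begin{equation}\label{E:factor}
a_\ren(k;q)=\prod_j\Bigl[\frac{k-i\beta_j}{k+i\beta_j}\,e^{2i\beta_j/k}\Bigr]\cdot\exp\Bigl\{-\frac i{2k}\int\frac{1+\xi^2}{\xi^2-4k^2}\,d\nu(\xi)\Bigr\}\quad\text{on }\C^+.
\end{equation}

Set $k=\eps e^{i\pi/6}$, so that $\eps^3=-ik^3$, and let $\eps\downarrow0$. The logarithm of the modulus of the $j$th factor in \eqref{E:factor} is $O(\min\{\beta_j^3\eps^{-3},\beta_j\eps^{-1}\})$. By dominated convergence,
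$$
\eps^3\log|a_\ren(k;q)|=o(1)-\Re\int\frac{k^2(1+\xi^2)}{2(\xi^2-4k^2)}\,d\nu\longrightarrow\tfrac18\nu(\{0\})>0.
$$
However, $\log|{\det}_2(1+K)|\le\frac12\|K\|_{\I_2}^2$, so \eqref{E:HS} gives
$$
\eps^3\log|a_\ren(k;q)|\le\int\frac{2\eps^2|\hat q(0,\xi)|^2}{\xi^2+4\eps^2}\,d\xi\longrightarrow0.
$$
This is a contradiction.
\end{proof}

The virial argument uses Kato's identity \cite{Kato}. As in \cite{AMV,BK}, we apply it after a transformation of Miura--Gardner type. Fix $\kappa\gg1+A^2$. We have
$$
\|(\partial+2\kappa)^{-1}\|_{H^{-1}\to L^2}\le1\qtq{and}\|(\partial+2\kappa)^{-1}\|_{L^1\to L^2}\le(4\kappa)^{-1/2}.
$$
So for $\|p\|_{H^{-1}}\le A$, contraction mapping gives a solution $w=w[p]$ of
\begin{equation}\label{E:Gardner}
w'+2\kappa w+w^2=p,\qquad\|w\|_{L^2}\le2\|p\|_{H^{-1}}.
\end{equation}
It is unique in the ball $\|w\|_{L^2}\le2A$ and depends continuously on $p$.

If $p_n\to p$ locally, then $w_n=w[p_n]\to w[p]$ in $L^2_{\mathrm{loc}}$. Indeed, for $\chi\in C_c^\infty$ we have $(\partial+2\kappa)(\chi w_n)=\chi p_n+\chi'w_n-\chi w_n^2$, which is precompact in $H^{-1}$. So $w_n$ is precompact in $L^2_{\mathrm{loc}}$, and every limit point solves \eqref{E:Gardner}.

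For a Schwartz solution of \eqref{KdV}, $w=f_-'/f_--\kappa$ with $k=i\kappa$, and this is a Schwartz function. By \eqref{E:Lax}, $\partial_tw=(-w''+6\kappa w^2+2w^3)'$. Consequently,
\begin{equation}\label{E:Kato}
\partial_t(w^2)=\bigl[-(w^2)''+\mathcal E(w)\bigr]',\qtq{where}\mathcal E(w)=3(w')^2+8\kappa w^3+3w^4\ge-\tfrac{16}3\kappa^2w^2.
\end{equation}
Applying this to the traveling wave with profile $W_j:=w[S_{\beta_j}]$ gives
\begin{equation}\label{E:Wj}
\int\mathcal E(W_j)+4\beta_j^2W_j^2\,dx=0.
\end{equation}

\begin{proof}[Proof of \eqref{E:resH}]
Write $w(t)=w[q(t)]=\Sigma+u$, where $\Sigma=\sum_{j\le J}W_j(\cdot-x_j(t))$. Let $\eps_J=\beta_{J+1}^{3/2}$, so that $\|W_j\|_{L^2}\lesssim\eps_J$ for $j>J$. Below, $o(1)$ refers to $t\to\infty$ with all other parameters fixed, and constants do not depend on $J$.

Proposition~\ref{P:limits} and the proof of \eqref{E:resX} carry over to $w$ by the local continuity just shown. Thus $u(t,\cdot+x_j(t))\to0$ in $L^2_{\mathrm{loc}}$ for $j\le J$, and
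\begin{equation}\label{E:u}
\|u\|_{L^2}\le2A+o(1),\qquad\|u\|_Y:=\sup_y\|u\|_{L^2(y,y+1)}\lesssim\eps_J+o(1).
\end{equation}
In particular, the cross terms in $w^2$ tend to zero in $L^1$, and so
\begin{equation}\label{E:ru}
r_J=u'+2\kappa u+u^2+o(1)\quad\text{in }H^{-1}.
\end{equation}

Let $P_\sigma$ be a smooth Fourier cutoff with symbol between $0$ and $1$, equal to one on $[-\sigma,\sigma]$ and supported in $[-2\sigma,2\sigma]$. Summing over unit intervals gives $\|u^2\|_{H^{-1}}\lesssim\|u\|_Y\|u\|_{L^2}$. So \eqref{E:u}, \eqref{E:ru}, and Lemma~\ref{L:low} imply
\begin{equation}\label{E:ulow}
\Theta(\sigma):=\limsup_{J\to J^*}\ \limsup_{t\to\infty}\|P_\sigma u\|_{L^2}^2\longrightarrow0\quad\text{as }\sigma\downarrow0.
\end{equation}

\emph{Step 1: Large speeds.} Let $\omega(x)=1+\tanh(x/2)$, so that $|\omega'''|\le\omega'$. By \eqref{E:Kato}, the integral $\int w(t,x)^2\omega(x-6\kappa^2t-y)\,dx$ is non-increasing in $t$ for each $y$. This holds for Schwartz solutions and extends to $q$ by continuity. Taking $y=t$ and $V=6\kappa^2+1$, we get
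$$
\int_{x>Vt}w(t,x)^2\,dx\le\int w(0,x)^2\omega(x-t)\,dx\to0.
$$
As $4\beta_1^2<V$, it follows that $\|u\|_{L^2(x>Vt)}\to0$.

\emph{Step 2: The virial inequality.} Fix $0<\sigma<1$. Choose a smooth function $0\le\chi\le1$ that is supported in $[-\sigma^2,V+1]$, non-decreasing on $(-\infty,V]$, and equal to one on $[-\frac12\sigma^2,V]$. Then $\varphi(s)=\int_{-\infty}^s\chi^2$ is bounded and satisfies
\begin{equation}\label{E:weight}
\varphi(s)\le(s+\sigma^2)\chi(s)^2\ \text{ for }s\le V,\qquad\varphi(s)\ge\tfrac14\sigma^2\ \text{ for }s\ge-\tfrac14\sigma^2.
\end{equation}
With $\chi_t(x)=\chi(x/t)$, define
$$
M(t)=\int w^2\varphi(\tfrac xt)\,dx\qtq{and}\mathcal J(t)=\int\bigl[\mathcal E(w)+\tfrac xtw^2\bigr]\chi_t^2\,dx,
$$
where $\mathcal J(t)=+\infty$ if $\chi_tw'\notin L^2$.

For Schwartz solutions, \eqref{E:Kato} gives $(tM)'=M-\mathcal J+O(t^{-2})$. Because $8\kappa w^3+3w^4+6\kappa^2w^2\ge0$, the functional $\mathcal J$ is lower semicontinuous in $(t,w)\in[1,\infty)\times L^2$ and is at least $-C\|w\|_{L^2}^2$. By Fatou's lemma, our solution therefore obeys $tM(t)\le C_\sigma+\int_1^t(M-\mathcal J)\,ds$. Hence $\limsup M\le\limsup(M-\mathcal J)$.

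Now $M(t)=M_u(t)+\sum_{j\le J}\varphi(4\beta_j^2)\|W_j\|_{L^2}^2+o(1)$, where $M_u=\int u^2\varphi(x/t)\,dx$. Cancelling the constant, we arrive at
\begin{equation}\label{E:virial}
\limsup_{t\to\infty}M_u\le\limsup_{t\to\infty}\,(M_u-\mathcal J).
\end{equation}

\emph{Step 3: A lower bound on $\mathcal J$.} We need only consider times at which $\mathcal J$ is finite, so that $\chi_tu\in H^1$. Expand $w=\Sigma+u$ in $\mathcal J$, using $w^4\ge\Sigma^4+4\Sigma^3u$. The terms containing only $\Sigma$ sum to $o(1)$, by \eqref{E:Wj} and $x_j(t)/t\to4\beta_j^2$. The mixed terms are at most quadratic in $u$. They are $o(1)$ by the local convergence of $u$; for $\Sigma'u'$, we first integrate by parts. Thus
$$
\mathcal J\ge\int\bigl[3(u')^2+8\kappa u^3+\tfrac xtu^2\bigr]\chi_t^2\,dx-o(1).
$$
Sobolev embedding on unit intervals gives $\int|u|^3\chi_t^2\lesssim\|u\|_Y\|\chi_tu\|_{H^1}^2$. We also have $\|\chi_t'\|_{L^\infty}=o(1)$. So for $J$ sufficiently close to $J^*$, \eqref{E:u} yields
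$$
\mathcal J\ge\|(\chi_tu)'\|_{L^2}^2+\int\tfrac xtu^2\chi_t^2\,dx-C\eps_J-o(1).
$$
Combining this with \eqref{E:weight}, Step 1, and $\|[P_\sigma,\chi_t]\|_\op=o(1)$, we obtain
\begin{align*}
M_u-\mathcal J&\le\sigma^2\|\chi_tu\|_{L^2}^2-\|(\chi_tu)'\|_{L^2}^2+C\eps_J+o(1)\\
&\le\sigma^2\|P_\sigma u\|_{L^2}^2+C\eps_J+o(1).
\end{align*}
By \eqref{E:virial} and the second part of \eqref{E:weight},
$$
\limsup_{J\to J^*}\ \limsup_{t\to\infty}\int_{x>-\sigma^2t/4}u^2\,dx\le4\Theta(\sigma).
$$
The claim \eqref{E:resH} now follows from \eqref{E:ru} and \eqref{E:ulow}.
\end{proof}

\section{Orbital and asymptotic stability}\label{S:OS}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{T:main}]
By \eqref{E:ZF}, $\M_{\vec\beta}$ is bounded in $H^{-1}$. So Proposition~\ref{P:flow} lets us choose $A$, as in Lemma~\ref{L:Taylor}, such that $\sup_t\|q(t)\|_{H^{-1}}<A$ whenever $\delta\le1$. Let $\kappa=1+4A^2$ and $\tilde\beta_j=\beta_j(q(0))$. For $\delta_0$ small, \eqref{E:upper} and the conservation laws give
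$$
\max_{j\le N}|\tilde\beta_j-\beta_j|\lesssim\delta,\qquad\tilde\beta_{N+1}^2\lesssim\delta^{4/3},\qquad D(q(t))=D(q(0))\lesssim\delta^2.
$$
In particular, the gap hypothesis of Theorem~\ref{T:var} holds at all times, with $d$ depending only on $\vec\beta$. That theorem places $q(t)$ within $O(\delta)$ of $\M_{(\tilde\beta_1,\dots,\tilde\beta_N)}$. Now \eqref{E:lip} follows from \eqref{E:Haus}.

The function $r$ is the remainder $r_N$ of Theorem~\ref{T:res}, so \eqref{E:resX} gives the first part of \eqref{E:as}. For the second, let $v>4\tilde\beta_{N+1}^2$. The solitons with $j>N$ have speeds less than $v$. So for every finite $N\le J\le J^*$ and every $v'>0$,
$$
\limsup_{t\to\infty}\|r_N(t)\|_{H^{-1}(x>vt)}\le\limsup_{t\to\infty}\|r_J(t)\|_{H^{-1}(x>-v't)}.
$$
By \eqref{E:resH}, the left-hand side is zero.
\end{proof}

\section{Higher regularity}\label{S:Hs}

It remains to prove Corollary~\ref{C:Hs}. As in \cite[\S6]{KV}, the tools are the polynomial conservation laws and equicontinuity. To keep the bound linear in $\delta$, we correct the conservation laws so that multisolitons become critical points.

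\begin{proof}[Proof of Corollary~\ref{C:Hs}\textup{(a)}]
Consider the conserved quantities
$$
D_0(q)=\int q^2\,dx-\tfrac{16}3\sum_{j\le N}\beta_j(q)^3,\qquad D_1(q)=\int(q')^2+2q^3\,dx+\tfrac{64}5\sum_{j\le N}\beta_j(q)^5.
$$
Both vanish on $\M_{\vec\beta}$, which also shows that $\M_{\vec\beta}$ is bounded in $H^1$. For $q\in\Sch$ near $\M_{\vec\beta}$, the number $\beta_{N+1}(q)$ is small, so \eqref{E:ZF} gives $D_0\ge0$ and $D_0+D_1\ge0$. Hence the first variations of $D_0$ and $D_1$ vanish at each $Q\in\M_{\vec\beta}$. Expanding $\beta_j$ by means of Lemma~\ref{L:Taylor}, we get
\begin{align*}
D_0(Q+h)&=\int h^2\,dx+O(\|h\|_{H^{-1}}^2),\\
D_1(Q+h)&=\int(h')^2+6Qh^2+2h^3\,dx+O(\|h\|_{H^{-1}}^2),
\end{align*}
uniformly in $Q$ and for $\|h\|_{H^{-1}}<\delta_1$. These formulas hold first for $h\in\Sch$ and then, by continuity, in $L^2$ and $H^1$, respectively.

Suppose $\dist_{H^s}(q(0),\M_{\vec\beta})<\delta\ll1$. The expansions show that $|D_0(q)|\lesssim\delta^2$, and also $|D_1(q)|\lesssim\delta^2$ if $s=1$. By \eqref{E:lip}, at any time we may write $q(t)=Q+h$ with $\|h\|_{H^{-1}}\lesssim\delta$. The first expansion then gives $\|h\|_{L^2}\lesssim\delta$. If $s=1$, the second gives $\|h'\|_{L^2}^2\lesssim\delta^2+\delta^{5/2}\|h'\|_{L^2}^{1/2}$, and so $\|h'\|_{L^2}\lesssim\delta$.
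\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Hs}\textup{(b)} and \textup{(c)}]
If $q(0)\in L^2$, then \eqref{E:HS} and \eqref{E:series} give
$$
\|q(t)\|_{L^2}^2-8\kappa^3\alpha(\kappa;q(t))=\int\frac{\xi^2|\hat q(t,\xi)|^2}{\xi^2+4\kappa^2}\,d\xi+O(\kappa^{-3/2}),
$$
uniformly in $t$. The left-hand side is conserved, so the orbit is equicontinuous in $L^2$. Moreover, $\sum_j\|S_{\beta_j}\|_{H^1}^2<\infty$. So the functions $r_J(t)$, with $t$ large depending on $J$, form a bounded equicontinuous family in $L^2$.

This remains true after multiplication by translates of a fixed smooth cutoff. We choose the translate that equals one on $x>-vt$ and is supported in $x>-vt-1$. For large $t$, the $H^{-1}$ norm of the product is $O(\|r_J(t)\|_{H^{-1}(x>-2vt)})$. On an $L^2$-equicontinuous family, smallness in $H^{-1}$ implies smallness in $L^2$. Thus (b) follows from \eqref{E:resH}.

If $q(0)\in H^1$, then the orbit is bounded in $H^1$. The local convergence in the proof of \eqref{E:resX} is then uniform on compact sets, which gives \eqref{E:resX} in $L^\infty$. When $L_{q(0)}\ge0$, the case $J=0$ shows that $\|q(t)\|_{L^\infty}\to0$. Otherwise, \eqref{E:window} shows that $q(t,x_1(t))\to-2\beta_1^2\ne0$.
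\end{proof}

\begin{thebibliography}{99}

\bibitem{AMV} M. A. Alejo, C. Mu\~noz, and L. Vega, \emph{The Gardner equation and the $L^2$-stability of the $N$-soliton solution of the Korteweg--de Vries equation}, Trans. Amer. Math. Soc. \textbf{365} (2013), 195--212.

\bibitem{BKV} R. Badreddine, R. Killip, and M. Vi\c{s}an, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.

\bibitem{Ben} T. B. Benjamin, \emph{The stability of solitary waves}, Proc. Roy. Soc. London Ser. A \textbf{328} (1972), 153--183.

\bibitem{Bona} J. Bona, \emph{On the stability theory of solitary waves}, Proc. Roy. Soc. London Ser. A \textbf{344} (1975), 363--374.

\bibitem{BP} S. V. Breimesser and D. B. Pearson, \emph{Asymptotic value distribution for solutions of the Schr\"odinger equation}, Math. Phys. Anal. Geom. \textbf{3} (2000), 385--403.

\bibitem{BK} T. Buckmaster and H. Koch, \emph{The Korteweg--de Vries equation at $H^{-1}$ regularity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015), 1071--1098.

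\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. \textbf{203} (1999), 341--347.

\bibitem{DT} P. Deift and E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. \textbf{32} (1979), 121--251.

\bibitem{Eck} J. Eckhardt, \emph{Long-time asymptotics for the Korteweg--de Vries equation with integrable reflectionless initial data}, arXiv:2311.01878.

\bibitem{ES} W. Eckhaus and P. Schuur, \emph{The emergence of solitons of the Korteweg--de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. \textbf{5} (1983), 97--116.

\bibitem{GGM} L. Gassot, P. G\'erard, and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

\bibitem{GT} K. Grunert and G. Teschl, \emph{Long-time asymptotics for the Korteweg--de Vries equation via nonlinear steepest descent}, Math. Phys. Anal. Geom. \textbf{12} (2009), 287--324.

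\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. \textbf{8} (1983), 93--128.

\bibitem{KV19} R. Killip and M. Vi\c{s}an, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. \textbf{190} (2019), 249--305.

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{Orbital stability of KdV multisolitons in $H^{-1}$}, Comm. Math. Phys. \textbf{389} (2022), 1445--1473; arXiv:2009.06746.

\bibitem{KVZ} R. Killip, M. Vi\c{s}an, and X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. \textbf{28} (2018), 1062--1090.

\bibitem{KT} H. Koch and D. Tataru, \emph{Multisolitons for the cubic NLS in 1-d and their stability}, arXiv:2008.13352.

\bibitem{Kot} S. Kotani, \emph{On limit set of KdV flow: An extension of Remling theorem}, arXiv:1304.6785.

\bibitem{Lau} T. Laurens, \emph{Multisolitons are the unique constrained minimizers of the KdV conserved quantities}, arXiv:2206.09050.

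\bibitem{MS} J. H. Maddocks and R. L. Sachs, \emph{On the stability of KdV multi-solitons}, Comm. Pure Appl. Math. \textbf{46} (1993), 867--901.

\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the subcritical gKdV equations revisited}, Nonlinearity \textbf{18} (2005), 55--80.

\bibitem{MMT} Y. Martel, F. Merle, and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. \textbf{231} (2002), 347--373.

\bibitem{MV} F. Merle and L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003), 735--753.

\bibitem{MP} T. Mizumachi and D. Pelinovsky, \emph{B\"acklund transformation and $L^2$-stability of NLS solitons}, Int. Math. Res. Not. (2012), 2034--2067.

\bibitem{Mol} L. Molinet, \emph{A note on ill posedness for the KdV equation}, Differential Integral Equations \textbf{24} (2011), 759--765.

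\bibitem{PT} H.-Y. Pan and S.-F. Tian, \emph{Soliton resolution conjecture and soliton gases for the Benjamin--Ono equation with infinite-order multisolitons in the sharp well-posedness space}, arXiv:2610.38198.

\bibitem{Rem} C. Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Math. Phys. Anal. Geom. \textbf{10} (2007), 359--373.

\bibitem{Rem2} C. Remling, \emph{Generalized reflection coefficients}, Comm. Math. Phys. \textbf{337} (2015), 1011--1026.

\bibitem{Ryb} A. Rybkin, \emph{Regularized perturbation determinants and KdV conservation laws for irregular initial profiles}, Oper. Theory Adv. Appl. \textbf{203} (2010), 427--444.

\bibitem{ZK} N. J. Zabusky and M. D. Kruskal, \emph{Interaction of ``solitons'' in a collisionless plasma and the recurrence of initial states}, Phys. Rev. Lett. \textbf{15} (1965), 240--243.

\bibitem{ZF} V. E. Zakharov and L. D. Faddeev, \emph{Korteweg--de Vries equation: A completely integrable Hamiltonian system}, Funct. Anal. Appl. \textbf{5} (1971), 280--287.

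\end{thebibliography}

\end{document}
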